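\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fM}{\mathfrak{M}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\arsinh}{arsinh}

\title{Traces of high powers of Frobenius for the quadratic twists of an elliptic curve over a fixed function field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be an elliptic curve over $\F_q(t)$ with non-constant $j$-invariant, where $(q,6)=1$. Comeau-Lapointe computed the average trace of the $n$th power of Frobenius over the quadratic twists of $E$ for $n\le(1-\epsilon)M$, where $M$ is the degree of the $L$-function. For every fixed $q\geq1163$, we compute it with a power saving for $n\le(\sigma_q-\epsilon)M$. The number $\sigma_q>1$ is explicit, independent of $E$, and asymptotic to $q^{1/4}/(2e)$. This proves the Katz--Sarnak conjecture on the one-level density for Fourier support in $(-\sigma_q,\sigma_q)$, a range that distinguishes $SO(\mathrm{even})$ from $SO(\mathrm{odd})$.
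\end{abstract}

\maketitle

\section{Background}

\subsection{Elliptic curves}
We fix a power $q$ of a prime $p\geq5$ and an elliptic curve $E/\F_q(t)$ with non-constant $j$-invariant. We also fix a monic square-free $R\in\F_q[t]$ divisible by all finite primes of bad reduction. For $(C,R)=1$, let $\mathcal H_{N,C}$ be the set of monic square-free $D$ of degree $N$ with $D\equiv C\bmod R$. The average over this set is written $\langle\cdot\rangle_{N,C}$, and $N$ is always large. We put $|f|=q^{\deg f}$ and $\chi_D(f)=(\frac Df)$. For a prime $P\nmid R$, the trace of Frobenius of $E$ at $P$ is $\lambda_P|P|^{1/2}$, with $|\lambda_P|\le2$. Implied constants may depend on $E$, $q$, $R$ and the parameter $\sigma$ below.

\subsection{$L$-functions}
The complete $L$-function of the twist of $E$ by $D$ is $\det(1-qu\Theta_D)$, where $\Theta_D$ is a conjugacy class in $O(M)$ (see \cite{De,Ka2}). The difference $M-2N$ depends only on $E$ and the parity of $N$. With $x_P=(w/\sqrt q)^{\deg P}$, we have
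\begin{equation}\label{eq:euler}
\mathcal L_D(w):=\det(1-w\Theta_D)=L_R(w)\prod_{P\nmid R}\big(1-\chi_D(P)\lambda_Px_P+\chi_D(P)^2x_P^2\big)^{-1}.
\end{equation}
Here $L_R$ collects the factors at infinity and at the primes dividing $R$. It depends only on $C$ and $N\bmod2$, and has no zero or pole in $|w|<q^{1/2}$.

The functional equation is $\mathcal L_D(w)=\varepsilon w^M\mathcal L_D(1/w)$, where $\varepsilon=\det(-\Theta_D)$. The sign $\varepsilon$ is constant on $\mathcal H_{N,C}$. Indeed, the local root numbers at the primes dividing $D$ have product $(-1)^{N(q-1)/2}$, and the others depend only on $C$ and $N$.

Let $O^\varepsilon(M)=\{\Theta\in O(M):\det(-\Theta)=\varepsilon\}$, and let $\eta_n$ be the indicator function of the even integers. Weyl's integration formula gives, for $n\geq1$,
\begin{equation}\label{eq:haar}
\int_{O^\varepsilon(M)}\tr\Theta^n\,d\Theta=\eta_n-\varepsilon\,\mathbf 1_{n\geq M}\,\eta_{n-M}.
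\end{equation}

\subsection{Configuration spaces}\label{sec:conf}
Most of the proof takes place over $\C$. Let $U=\C\setminus S$ with $|S|=s$, and let $\cF$ be an irreducible local system on $U$ of rank two and trivial determinant. Then $s\geq2$. Neither $\Sym^2\cF$ nor any rank one twist of $\cF$ has invariants or coinvariants.

Let $U^{(N)}$ be the space of monic polynomials of degree $N$ with all roots in $U$, and let $X_N=X_N(U)$ be its square-free locus. A sheaf $\cE$ on $U$ has a symmetric power $\cE^{(N)}$ on $U^{(N)}$. Its stalk at $\prod(t-y)^{e_y}$ is $\bigotimes\Sym^{e_y}\cE_y$, and
\[R\Gamma_c(U^{(N)},\cE^{(N)})=\Sym^NR\Gamma_c(U,\cE).\]
Symmetric powers always follow the sign rule. A \emph{character} is a local system $\psi^{(N)}$ on $X_N$ with $\psi$ of rank one, and we denote it by $\psi$ too. The characters are exactly the rank one local systems on which half-twists act trivially. All our estimates are uniform in $\psi$.

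Let $\chi_D$ also denote the rank one local system of $\sqrt D$, extended by zero at the roots of $D$. We use two local systems on $X_N$, with stalks
\[V=H^1(\mathbb P^1,j_*(\cF\otimes\chi_D)),\qquad V^c=H^1_c(U,\cF\otimes\chi_D),\]
where $j:U\to\mathbb P^1$ is the inclusion. The first is orthogonal of rank $2N+O(1)$. Half-twists act on it unipotently (see \eqref{eq:braiding}), so $\det V$ is a character.

The kernel $T$ of the surjection $V^c\to V$ consists of the local invariants at $S\cup\{\infty\}$. It is a sum of at most $2s+2$ characters. For any super vector space $J$, we have the Koszul resolution
\begin{equation}\label{eq:koszul}
\Lambda^\bullet(T\otimes J)\otimes\Sym^{r-\bullet}(V^c\otimes J)\longrightarrow\Sym^r(V\otimes J).
\end{equation}
When $J=\C^{1|1}$, the target is $\bigoplus_{k+m=r}\Lambda^kV\otimes\Sym^mV$.

We write $V_{[\mu]}$ for the irreducible representation of $O(V)$ attached to a partition $\mu$, so that $\Sym^mV=V_{[m]}\oplus\Sym^{m-2}V$. As $V$ is self-dual, Poincar\'e duality lets us pass between $H^i$ and $H_c^{2N-i}$ at the cost of inverting $\psi$.

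The following result is due to Getzler \cite{Ge}. For arbitrary coefficients, see the first main theorem and the last section of \cite{Pe}.

\begin{proposition}\label{pr:getzler}
Let $\cE$ be a local system of graded super vector spaces on $U$. There is a spectral sequence, natural in $\cE$,
\[\Sym\Big(\bigoplus_{n\geq1}H_c^*(U,\Lie_n\cE)[1-n]\Big)\Longrightarrow\bigoplus_{N\geq0}H_c^*(X_N,\cE^{(N)}),\]
where $(\Lie_n\cE)[-n]\subset\cE^{\otimes n}[-n]$ is the part of length $n$ of the free graded Lie algebra on $\cE[-1]$.
\end{proposition}

Suppose that $\cE$ is an ordinary local system. The generators of length $n$ then have degree $n$ or $n+1$. If $\cE$ has rank one, there are none with $n\geq3$, and $H_c^2(U,\Lie_2\cE)$ gives at most one generator, which is odd. Hence
\begin{align}
H_c^j(X_N,\cE^{(N)})&=0\quad\text{for }j>N+1,&&\text{if $\cE$ is non-trivial of rank one},\label{eq:van1}\\
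H_c^j(X_N,\cE^{(N)})&=0\quad\text{for }j>3N/2,&&\text{if $\cE$ has no coinvariants}.\label{eq:van2}
\end{align}

\section{The explicit formula}

We express the traces through a ratio of $L$-functions rather than a sum over primes. Define $r_N(k,m)$ by
\[\Big\langle(1-z^2)\frac{\mathcal L_D(w)}{\mathcal L_D(z)}\Big\rangle_{N,C}=\sum_{k,m\geq0}r_N(k,m)w^kz^m.\]
Thus $(-1)^kr_N(k,m)$ is the average trace of $\Theta_D$ on $\Lambda^kV\otimes V_{[m]}$, with $V=\C^M$. Put $T_n=\langle\tr\Theta^n\rangle_{N,C}$ for $n\geq1$, and $T_n=0$ for $n\le0$.

\begin{lemma}[Explicit formula]\label{lm:ef}
We have
\[T_n-T_{n-2}=-\sum_{k+m=n}k\,r_N(k,m),\qquad r_N(k,m)=\varepsilon\,r_N(M-k,m).\]
\end{lemma}

\begin{proof}
For the first identity, apply $-w\partial_w$, set $w=z$, and use $-z\mathcal L_D'(z)/\mathcal L_D(z)=\sum_{n\geq1}\tr\Theta_D^n\,z^n$. The second is the functional equation.
\end{proof}

The main terms will be those of the ratios recipe \cite{CFZ}. With $y_P=(z/\sqrt q)^{\deg P}$, set
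\[A(w,z)=\sum_{k,m\geq0}r(k,m)w^kz^m=(1-z^2)\frac{L_R(w)}{L_R(z)}\prod_{P\nmid R}\frac1{|P|+1}\Big(1+\frac{|P|}2\sum_\pm\frac{1\pm\lambda_Py_P+y_P^2}{1\pm\lambda_Px_P+x_P^2}\Big).\]

\begin{lemma}\label{lm:G}
The function $G(w,z)=A(w,z)/(1-wz)$ is holomorphic for $|w|,|z|<q^{1/4}$, and $G(z,z)=1$. In particular, $r(k,m)\ll q^{-(k+m)/5}$.
\end{lemma}

\begin{proof}
For small $\epsilon>0$ and $|w|,|z|\le q^{1/4-\epsilon}$, the factor at $P$ is
\[1+(\lambda_P^2-1)x_P^2-\lambda_P^2x_Py_P+y_P^2+O(|P|^{-1-4\epsilon}).\]
So the product is a holomorphic function times
\[\frac{\mathcal S(w^2)}{\mathcal S(wz)}\cdot\frac{1-wz}{1-z^2},\]
where $\mathcal S(u)$ is $L(\Sym^2E,u/q^2)$ without its factors at $R$ and infinity. Since $j(E)$ is not constant, $\mathcal S$ is a polynomial with no zero in $|u|<q^{1/2}$ by \cite{De}. Finally, every factor of the product equals $1$ when $w=z$.
\end{proof}

We define $c_n$ and $c'_n$ by
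\[\sum_{n\geq1}c_nz^n=-z\,(\partial_wG)(z,z),\qquad\sum_{n\in\mathbb Z}c'_nz^n=\frac{G(1/z,z)-1}{1-z^2}.\]
The second function is holomorphic for $q^{-1/4}<|z|<q^{1/4}$, because $G(1,1)=G(-1,-1)=1$. Therefore
\begin{equation}\label{eq:c}
c_n,\ c'_n\ll q^{-|n|/5}.
\end{equation}
These numbers depend on $N$ only through its parity.

\section{Average of traces}

The function
\[F(\sigma)=\arsinh\sigma+\sigma\arsinh(1/\sigma)\]
increases from $0$ to $\infty$ on $(0,\infty)$. Let $\sigma_q$ be the solution of $F(\sigma_q)=\frac14\log q$. Then
\[\sigma_q=\frac{q^{1/4}}{2e}+O(q^{-1/4})\]
with an absolute constant. We have $\sigma_q>1$ exactly when $q>(1+\sqrt2)^8=1153.99\ldots$, that is, when $q\geq1163$. Likewise, $\sigma_q>2$ for $q\geq15127$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $q\geq1163$ and $1\le\sigma<\sigma_q$. There is $\delta=\delta(q,\sigma)>0$ such that, for $1\le n\le\sigma M$,
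\[\langle\tr\Theta^n\rangle_{N,C}=\int_{O^\varepsilon(M)}\tr\Theta^n\,d\Theta+c_n-\varepsilon\,c'_{n-M}+O(q^{-\delta N}).\]
In particular,
\[\langle\tr\Theta^n\rangle_{N,C}=\eta_n-\varepsilon\,\mathbf 1_{n\geq M}\,\eta_{n-M}+O\big(q^{-n/5}+q^{-|n-M|/5}+q^{-\delta N}\big).\]
\end{theorem}

\begin{proof}
We allow $\delta$ to decrease from line to line. Suppose that $k\le M/2$ and $k+m\le\sigma M$. Proposition \ref{pr:short} treats the short terms, for which $k+m\le N/4$, and Proposition \ref{pr:long} treats the others. With Lemma \ref{lm:G}, they give $r_N(k,m)=r(k,m)+O(q^{-\delta N})$. By the functional equation,
\[r_N(k,m)=r(k,m)+\varepsilon\,r(M-k,m)+O(q^{-\delta N})\]
whenever $0\le k\le M$ and $k+m\le\sigma M$.

We insert this in Lemma \ref{lm:ef}. By the decay of $r$, the sum can be extended to all $k\in\mathbb Z$. So, up to $O(q^{-\delta N})$, the difference $T_n-T_{n-2}$ is the coefficient of $z^n$ in
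\[-z(\partial_wA)(z,z)-\varepsilon z^M\big(MA(1/z,z)-z^{-1}(\partial_wA)(1/z,z)\big).\]
Since $A=(1-wz)G$ and $G(z,z)=1$, this expression equals
\[z^2-\varepsilon z^M+(1-z^2)\Big(\sum_nc_nz^n-\varepsilon z^M\sum_nc'_nz^n\Big).\]
We sum the coefficients of $z^n,z^{n-2},\ldots$ down to $z^2$ or $z$, and conclude with \eqref{eq:haar} and \eqref{eq:c}.
\end{proof}

\noindent\textbf{Remark 1.} Comeau-Lapointe \cite{CL}, following Rudnick's work on the hyperelliptic ensemble \cite{Ru}, obtained the main term $\eta_n$ for $n\le(1-\epsilon)M$. Meisner and S\"odergren \cite{MS} studied lower order terms in that range. To our knowledge, no range reaching $n=M$ was known in this family for any fixed $q$. The limit $q\to\infty$ with $N$ fixed is the subject of \cite{KS,Ka2}.

For quadratic Dirichlet $L$-functions, Wang \cite{Wa} obtained any fixed Fourier support once $q$ is large enough, from the stability theorems of \cite{BDPW,MPPR}. We take from him the idea of treating a ratio of $L$-functions cohomologically. For orthogonal families, his results assume homological stability as an axiom. We prove the stability that we need, together with a bound for the unstable Betti numbers. It is this bound, rather than the slope of stability, that determines $\sigma_q$.

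\medskip
\noindent\textbf{Remark 2.} One expects the theorem to hold for every $q$ and every $\sigma$, and we do not prove this. The cohomological estimate behind the theorem is false for $\sigma>\sigma_q$, as we show at the end of Section \ref{sec:long}.

Our modulus $R$ is square-free, whereas \cite{CL} uses the conductor of $E$. If $E$ has a finite prime of additive reduction and $R$ is the radical of the conductor, each of our families is a union of families of \cite{CL}. We do not separate these finer classes. They share the same root number and the same bad Euler factors.

\section{Contribution of the short terms}

\begin{proposition}\label{pr:short}
We have $|\mathcal H_{N,C}|\asymp q^N$. If $q\geq16$ and $k+m\le N/4$, then
\[r_N(k,m)=r(k,m)+O(N^2q^{-N/4}).\]
\end{proposition}

\begin{proof}
Let $f$ be monic and coprime to $R$, let $\psi$ be a Dirichlet character modulo $R$, and put $\chi=\psi\cdot(\frac\cdot f)$. This character is principal exactly when $\psi$ is principal and $f$ is a square. The generating series of $\chi$ over the monic square-free polynomials is $L(\chi,u)/L(\chi^2,u^2)$. By Weil's theorem, it is $O(4^{\deg f})$ on $|u|=q^{-1/2}$. It has a pole inside this circle only if $\chi$ is principal. That pole is at $u=1/q$, and it contributes
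\[q^N(1-q^{-1})\prod_{P\mid fR}(1+|P|^{-1})^{-1}\]
to the coefficient of $u^N$. Orthogonality of the characters $\psi$ now gives $|\mathcal H_{N,C}|\asymp q^N$ and
\[\langle\chi_D(f)\rangle_{N,C}=\mathbf 1_{f=\square}\prod_{P\mid f}\frac{|P|}{|P|+1}+O(4^{\deg f}q^{-N/2}).\]
We expand $\mathcal L_D(w)/\mathcal L_D(z)$ by \eqref{eq:euler} and average term by term. The squares give $A(w,z)$. The Dirichlet coefficients of the product in \eqref{eq:euler} and of its inverse are bounded by the divisor function. So the error in bidegree $(k,m)$ is $O(N^2(4\sqrt q)^{k+m}q^{-N/2})$, and $4\sqrt q\le q$.
\end{proof}

\section{Stable cohomology}

In this section, $i$ and $m$ are fixed and $N\to\infty$. We first keep $k$ fixed as well. For the plane and trivial $\cF$, the corresponding groups are computed exactly in \cite{BDPW}. We only need upper bounds.

\begin{lemma}\label{lm:stable}
The following hold when $N$ is large in terms of $i,k,m,s$.
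\begin{enumerate}
\item[(a)] The group $H^i(X_N,\psi\otimes\Lambda^kV\otimes\Sym^mV)$ has dimension $O_s(10^i)$, and it vanishes if $k>4i+1$.
\item[(b)] The group $H^i(X_N,\psi\otimes\Lambda^kV\otimes V_{[m]})$ vanishes if $k+m>4i+2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We bound $H_c^{2N-i}(X_N,\psi\otimes\Sym^r(V\otimes J))$, naturally in $J$. We call $i$ the \emph{defect} and $r$ the \emph{$J$-degree}.

With $V^c$ in place of $V$, this group is $H_c^{2N-i}$ of $X_N\times U^{(r)}$ with coefficients in $\psi\otimes(\cF\otimes\chi_D\otimes J[1])^{(r)}$. Stratify the polynomials $f\in U^{(r)}$ by the multiplicities of their roots. If $f$ is not a square, the coefficients on the fibre $X_N(U\setminus f)$ are copies of the non-trivial character $\psi\chi_f$, placed in degree $-r$. By \eqref{eq:van1}, such a stratum contributes only in degrees at most $N+r+1$, so we may ignore it.

If $f$ is a square, the only effect of $\chi_D$ is to make $D$ and $f$ coprime. So the square strata, for all $N$ and $r$ together, give $\bigoplus_nH_c^*(X_n,\cE^{(n)})$, where
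\[\cE=\psi\oplus\bigoplus_{j\geq1}\cE_j,\qquad\cE_j=\Sym^{2j}(\cF\otimes J[1]).\]
We apply Proposition \ref{pr:getzler}. Consider a generator coming from $H_c^e(U,-)$, with $e\in\{1,2\}$, and from a Lie word of length $n$ made of $\cE_{j_1},\ldots,\cE_{j_b}$ and $n-b$ copies of $\psi$. Its defect is
\[(2-e)+(n-1)+\sum_\nu(2j_\nu-2).\]
Its $J$-degree $\sum2j_\nu$ is therefore at most twice its defect plus $2$.

There are two spaces of generators of defect zero. One is $H_c^2(U,\psi)$, which has dimension at most one and only adjusts $N$. The other is $H_c^2(U,\Lambda^2(\cF\otimes J))=\Sym^2J$.

Passing from $V^c$ to $V$ by \eqref{eq:koszul} changes $\psi$, and adds the generators $T\otimes J$, of defect one and $J$-degree one. For any local system on $U$, the dimensions of $H_c^2$ and $H_c^1$ are at most $1$ and $s$ times the rank. We conclude that our group is bounded, as a representation of the group of even automorphisms of $J$, by the part of defect $i$ and $J$-degree $r$ of
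\begin{equation}\label{eq:P}
\Sym(\Sym^2J)\otimes\Sym(\mathcal P).
\end{equation}
Here $\mathcal P$ is independent of $N$ and $\psi$. Its elements have positive defect, and their $J$-degree is at most four times their defect.

For (a), take $J=\C^{1|1}$. Then $\cE_j$ has rank $8j$, so the series counting $\mathcal P$ by defect is dominated by
\[(4s+4)x+(1+sx)\sum_{n\geq1}x^{n-1}\Big(1+\frac8{(1-x^2)^2}\Big)^n.\]
This converges at $x=1/10$, and hence so does the series of $\Sym(\mathcal P)$. The space $\Sym^2J$ has an even generator with $(k,m)=(0,2)$ and an odd generator with $(k,m)=(1,1)$. So $\Sym(\Sym^2J)$ has dimension at most one in each bidegree and vanishes for $k>1$. This proves (a).

For (b), take $J$ even and of large dimension, so that $\Sym(V\otimes J)=\bigoplus_\lambda S_\lambda V\otimes S_\lambda J$. The constituents of $\Sym(\Sym^2J)$ are the $S_\nu J$ for which all parts of $\nu$ are even. By \eqref{eq:P}, it follows that $H^i(X_N,\psi\otimes S_\lambda V)=0$ for large $N$ if $\lambda$ has more than $4i$ odd parts.

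We use two stable branching rules \cite{HTW}. The first says that the multiplicity of $V_{[\mu]}$ in $S_\lambda V$ is the sum of the Littlewood--Richardson coefficients $c^\lambda_{\mu\nu}$ over the $\nu$ with even parts. Given $\mu$, choose $\nu$ with $|\mu|$ distinct even parts, and add one to each part to get $\lambda$. The boxes of $\lambda/\nu$ lie in distinct rows and columns, so $c^\lambda_{\mu\nu}>0$. Hence $H^i(X_N,\psi\otimes V_{[\mu]})=0$ for large $N$ if $|\mu|>4i$.

The second rule says that a constituent $V_{[\mu]}$ of $V_{[\alpha]}\otimes V_{[\alpha']}$ has $|\mu|=|\alpha|+|\alpha'|-2|\zeta|$ for some partition $\zeta$ contained in both $\alpha$ and $\alpha'$. For $\alpha=(1^k)$ and $\alpha'=(m)$, this gives $|\mu|\geq k+m-2$, and (b) follows.
\end{proof}

Since $\Lambda^kV\cong\det V\otimes\Lambda^{\dim V-k}V$, the lemma also applies when $2N-k$ is fixed. We need one more direction, halfway between these two. The proof is a cohomological version of the duality argument of \cite{Ru,CL}.

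\begin{lemma}\label{lm:middle}
If $|k-N|\le c$ and $N$ is large in terms of $i,m,c,s$, then
\[H^i(X_N,\psi\otimes\Lambda^kV\otimes\Sym^mV)=0.\]
\end{lemma}

\begin{proof}
We work with $H_c^{2N-i}$, and prove the statement for all $i,c,s,\cF,\psi$ at once. ``Bounded'' means bounded independently of $N$. By the Leray spectral sequence, fibring over a base of bounded dimension raises the top degree of $H_c^*$ by a bounded amount. So we may fix boundedly many points and add them to $S$.

By \eqref{eq:koszul}, we may replace $V$ by $V^c$. The local system $\Sym^mV^c$ is a summand of $H_c^m(U^m,(\cF\otimes\chi_D)^{\boxtimes m})$. We fix these $m$ points. The old $V^c$ is a quotient of the new one by a sum of characters, so another Koszul resolution reduces us to $m=0$.

Let $\mathcal K$ be the sheaf $\psi^{(N)}\otimes(\cF\otimes\chi_D)^{(k)}$ on $U^{(N)}\times U^{(k)}$. For each $D$, its cohomology along the second factor lies in degree $k$, and on $X_N$ it equals $\Lambda^kV^c$. We must show, for each $I\geq0$, that
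\begin{equation}\label{eq:claim}
H_c^j(X_N\times U^{(k)},\mathcal K)=0\qquad\text{for }j>2N+k-I
\end{equation}
when $N$ is large. This is clear for $I=0$, and we use induction on $I$.

On a stratum of $U^{(N)}\setminus X_N$, the polynomial $D$ has $N'$ simple roots and $b$ multiple roots, with $N'+b\le N-1$. If $2(N'+b)<2N-I$, the stratum has no cohomology in degrees $\geq2N+k-I$. Otherwise $N-N'$ is bounded, and we fix the multiple roots. By induction, the top degree is at most $2b+2N'+k-(I-1)<2N+k-I$. It is therefore enough to prove \eqref{eq:claim} with $U^{(N)}$ in place of $X_N$.

We now project to $f\in U^{(k)}$. The cohomology of the fibre is $\Sym^NR\Gamma_c(U\setminus f,\psi\chi_f)$. Consider a stratum on which $f$ has $b$ distinct roots.

Suppose first that $\psi\chi_f$ is non-trivial. The cohomology of the fibre is $\Lambda^NH$ in degree $N$, where $H=H_c^1(U\setminus f,\psi\chi_f)$. The stratum matters only if $N+2b>2N+k-I$, so $k-b$ is bounded. We fix the multiple roots, and the base becomes some $X_{k'}(U')$. As $\dim H=N+O(1)$, either $\Lambda^NH=0$ or
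\[\Lambda^NH=\det H\otimes\Lambda^eH^\vee\]
with $e$ bounded. Half-twists act on $H$ by transvections, so $\det H$ is a character. The natural map $H_c^1(U\setminus f,\psi^{-1}\chi_f)\to H^\vee$ has as kernel and cokernel sums of boundedly many characters, because the simple roots of $f$ carry no local invariants.

We apply this to each factor of $(H^\vee)^{\otimes e}$ and fix at most $e$ more points. This leaves groups $H_c^*(X_{k'}(U''),(\cF\otimes\psi')^{(k')})$ with $\psi'$ of rank one. By \eqref{eq:van2}, the stratum contributes only in degrees at most $N+3k/2+O(1)$.

Suppose next that $\psi\chi_f$ is trivial, so that $f$ is a square and $2b\le k$. The cohomology of the fibre in degree $2N-e$ is $\Lambda^eH_c^1(U\setminus f,\C)$. It matters only if $e$ and $k-2b$ are bounded. We fix the roots of multiplicity greater than two, and $e$ more points. This leaves $H_c^*(X_{b'}(U''),(\Sym^2\cF)^{(b')})$ with $b'\le k/2$. By \eqref{eq:van2}, the contribution lies in degrees at most $2N+3k/4+O(1)$.

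In both cases the bound is less than $2N+k-I$ for large $N$.
\end{proof}

\section{The shuffle algebra}

We now let $i$, $k$ and $m$ grow with $N$. Following Ellenberg, Tran and Westerland \cite{ETW}, we write the cohomology as $\Tor$ over a quantum shuffle algebra. Hoang \cite{Ho} did this for punctured planes. Vanishing and stability lines for such groups have been deduced from information in low degrees in \cite{ES,Ma1,Ma2}. We need to control their dimensions as well, and for this we use Lyndon words.

Keep all configurations in a large disc, and choose a base point on its boundary. Let $Z_N$ be the space of $1$-cocycles of $\pi_1(U\setminus D)$ with values in $\cF\otimes\chi_D$ whose classes vanish around each point of $S$. It is a local system on $X_N$. The coboundaries form a trivial subsystem $\C^2$, and $V$ is the kernel of the map restricting $Z_N/\C^2$ to the loop at infinity. This gives two properties.
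\begin{enumerate}
\item[(Z1)] $Z_N$ has a filtration whose quotients are $V$ and at most four trivial lines.
\item[(Z2)] If $\cF\otimes\chi_D$ has no invariants at infinity, then $Z_N=V\oplus\C^2$. The summand $V$ consists of the cocycles vanishing on the loop at infinity.
\end{enumerate}

Evaluation on standard generators gives $Z_N=Z_0\oplus(\C^2)^N$, with $\dim Z_0\le2s$. A half-twist sends two consecutive generators $(g,g')$ to $(gg'g^{-1},g)$. Both have monodromy $-1$, so the values $(c,c')$ of a cocycle become $(2c-c',c)$. Put
\[\cW_N=\psi\otimes\Lambda Z_N^\vee\otimes\Sym Z_N^\vee,\qquad W=\Lambda[\xi_1,\xi_2]\otimes\C[y_1,y_2].\]
Then $\cW_{n+n'}=\cW_n\otimes W^{\otimes n'}$ as a representation of the product of $\pi_1(X_n)$ and the braid group on $n'$ strands. Viewing elements of $W\otimes W$ as polynomials $\Phi(c,c')$ in two sets of variables $(\xi_1,\xi_2,y_1,y_2)$, the braiding is
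\begin{equation}\label{eq:braiding}
(\beta\Phi)(c,c')=\Phi(2c-c',c).
\end{equation}
Let $\fA=\bigoplus_nW^{\otimes n}$ be the quantum shuffle algebra of $-\beta$. Its product $*$ is the sum over all shuffles, each acting through its positive braid lift. Everything is graded by $d=(N,k,m)$, where $N$ is the length, $k$ the exterior degree and $m$ the symmetric degree. Each graded piece has finite dimension.

\begin{lemma}\label{lm:tor}
There is a graded right $\fA$-module $\fM$ such that $\fM_N$ is a sum of $\binom{N+s-1}{s-1}$ copies of $\cW_N$, and
\[H^i(X_N,\cW_N)\cong\Tor^{\fA}_{N-i}(\fM,\C)_N\]
compatibly with $k$ and $m$.
\end{lemma}

\begin{proof}
Cut $U$ along $s$ disjoint rays from the points of $S$ to infinity. Identify what remains with the right half-plane, in such a way that the $2s$ sides of the rays become disjoint intervals of its edge. Decompose $X_N$ according to the numbers $n_1,\ldots,n_s\geq0$ of points on the rays and the numbers $a_1,\ldots,a_j\geq1$ of points on successive vertical lines. Each piece is an open cell of dimension $N+j$. These cells compute the Borel--Moore homology $H^{BM}_{N+j}=H^{N-j}$.

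With $n=\sum n_\nu$, the coefficient group of a cell is $\cW_n\otimes W^{\otimes a_1}\otimes\cdots\otimes W^{\otimes a_j}$. Let $\fM_n$ be the sum of one copy of $\cW_n$ for each $(n_1,\ldots,n_s)$. The chain groups are then $\fM\otimes\fA_+^{\otimes j}$, where $\fA_+$ is the augmentation ideal.

A cell has two kinds of faces. When two adjacent vertical lines merge, the boundary map is the shuffle product, exactly as in \cite{ETW}. (The two ways of ordering the points on a line lead to $\beta$ and $\beta^{-1}$, and we choose the first.) When the first line reaches the edge, only the first $n+a_1$ points are involved. So this part of the boundary is a map $\fM_n\otimes\fA_{a_1}\to\fM_{n+a_1}$, tensored with the identity. The square of the boundary vanishes, so these maps define an action, and the chain complex is the bar complex of $\fM$.
\end{proof}

We call the monomials of $W$ \emph{letters}, so that words form a basis of $\fA$. We order the letters totally, with $a>a'$ whenever $(m(a),k(a))$ is lexicographically \emph{smaller} than $(m(a'),k(a'))$. The four largest letters are those with $m=0$:
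\[1>\xi_1>\xi_2>\xi_1\xi_2.\]
Words are ordered lexicographically. A \emph{Lyndon word} is a non-empty word smaller than all its proper non-empty suffixes. It begins with its smallest letter. We use three standard facts (\cite{Ra}; \cite[Chapters 5--7, in particular Theorem 6.1]{Re}).
\begin{itemize}
\item Each word is uniquely a non-increasing product of Lyndon words, called its factors.
\item If two words of the same length have different first factors, the one with the larger first factor is larger.
\item The largest shuffle of two words $u,u'$ is the word $u\circ u'$ whose factors are those of $u$ and $u'$ together. It arises only from shuffles that move whole factors.
\end{itemize}

For a downward closed set $\cI$ of Lyndon words, let $\fA_\cI$ be the span of the words with all factors in $\cI$. We write $\fA_{\le l}$ and $\fA_{<l}$ in the obvious cases, $d(u)$ for the degree of a word, and $\langle d\rangle$ for a shift of degree. Parts (a) and (b) below are a form of the Lyndon bases of Kharchenko and Rosso, which Ufer \cite{Uf} extended to triangular braidings.

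\begin{lemma}\label{lm:lyndon}
\begin{enumerate}
\item[(a)] $\fA_\cI$ is a subalgebra. If $\cI'\subset\cI$, then $\fA_\cI$ is a free right $\fA_{\cI'}$-module on the words with all factors in $\cI\setminus\cI'$.
\item[(b)] Let $l$ be a Lyndon word and $Q_l=\fA_{\le l}\otimes_{\fA_{<l}}\C$. There are exact sequences of graded $\fA_{\le l}$-modules
\[0\to Q_l\langle2d(l)\rangle\to Q_l\to Y_l\to0,\qquad0\to\C\langle d(l)\rangle\to Y_l\to\C\to0.\]
\item[(c)] If $a$ is a letter with $m(a)>0$, the class of $Y_a$ in $\mathrm{Ext}^1_{\fA_{\le a}}(\C,\C)$ has cube zero.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:braiding}, $\beta(a\otimes a')$ is $\pm a'\otimes a$ plus terms whose first letter is a proper multiple of $a'$, and so is smaller than $a'$. A shuffle of $u$ and $u'$ either leaves the first letter of $u$ alone, or first carries the first letter of $u'$ across $u$. By induction on the length, its lift sends $u\otimes u'$ to plus or minus the shuffled word, plus smaller words. So all the words in $u*u'$ are at most $u\circ u'$, which shows that $\fA_\cI$ is a subalgebra. If all factors of $u$ exceed those of $u'$, then $u*u'$ is $\pm uu'$ plus smaller words. Freeness follows by triangularity.

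The word $l^r$ is the largest word of its length in $\fA_{\le l}$. So the words of $\fA_{\le l}$ that are not powers of $l$ span a two-sided ideal. By (a), the quotient is $Q_l$. In this quotient,
\[l^r*l^{r'}=\binom{r+r'}{r}_{\!\pm1}l^{r+r'},\]
where the Gaussian binomial is evaluated at the sign produced by exchanging two copies of $l$. For either sign, $\binom{r+2}{2}_{\pm1}\neq0$. So right multiplication by the word $l^2$ is injective, and its cokernel $Y_l$ is spanned by the empty word and $l$. This proves (b).

The cube in (c) lies in the dual of the part of length three of $\Tor_3^{\fA_{\le a}}(\C,\C)$. By the bar complex, this part consists of the braid invariant $\Phi\in W^{\otimes3}$ involving only letters $\le a$. These letters all have $m>0$. Regard $\Phi$ as a polynomial in the odd variables, whose coefficients are polynomials in $(p_1,p_2,p_3)\in(\C^2)^3$. The common zero locus of the coefficients contains $\{p_1=0\}$. It is closed and stable under all powers of the half-twists, and hence under the maps
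\[(p_j,p_{j+1})\mapsto\big(p_j+x(p_j-p_{j+1}),\ p_{j+1}+x(p_j-p_{j+1})\big),\qquad x\in\C.\]
Given a general point, we can use $j=2$ to move $p_2$ to a multiple of $p_1$ other than $p_1$. We can then use $j=1$ to move $p_1$ to $0$. So $\Phi=0$.
\end{proof}

Fix $0<\tau\le1/20$. For $d=(N,k,m)$, put
\[b_i^\cI(d)=\dim\Tor_{N-i}^{\fA_\cI}(\fM,\C)_d,\qquad h_\cI(d)=\sum_{i=0}^N\tau^ib_i^\cI(d).\]
We omit $\cI$ for the whole algebra. Define $g_l(d)$ in the same way as $h_{\le l}(d)$, with $Y_l$ in place of $\C$. The series counting the letters by $k+m$ is
\[B(v)=\Big(\frac{1+v}{1-v}\Big)^2.\]

\begin{proposition}\label{pr:betti}
Let $0<v<1$ and $\max(\tau^{1/2},\tau B(v))<\kappa<v^2$. Put
\[\phi_1(d)=\kappa^Nv^{-k-m},\qquad\phi_2(d)=(1+m)^4\,2^{(k-2N)/4}.\]
Then, with constants depending only on $s,\tau,v,\kappa$,
\[g_1(d)\ll\phi_1(d)+\phi_2(d),\qquad h(d)\ll\phi_1(d)+(1+m)^4.\]
\end{proposition}

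\begin{proof}
We start from $\fA_\emptyset=\C$ and adjoin the Lyndon words in increasing order. As $\kappa>\tau B(v)$,
\[h_\emptyset(d)=\tau^N\dim\fM_d\le\binom{N+s-1}{s-1}\tau^NB(v)^{N+s}v^{-k-m}\ll\phi_1(d).\]
Let $l$ be a Lyndon word of length $n$. By freeness, $\Tor^{\fA_{\le l}}(\fM,Q_l)=\Tor^{\fA_{<l}}(\fM,\C)$. So the two sequences of Lemma \ref{lm:lyndon}(b) give
\begin{align}
g_l(d)&\le h_{<l}(d)+\tau^{2n-1}h_{<l}(d-2d(l)),\label{eq:g}\\
h_{\le l}(d)&\le g_l(d)+\tau^{n-1}h_{\le l}(d-d(l)).\label{eq:down}
\end{align}
Call a letter $a$ \emph{special} if $v^{k(a)+m(a)}\geq\kappa$, and call every other Lyndon word \emph{ordinary}. There are finitely many special letters. They include the four largest, since $\kappa<v^2$.

\emph{Ordinary words.} Suppose that $h_{<l}\le K\phi$ and $\tau^{n-1}\phi(d-d(l))\le\gamma_l\phi(d)$, where $\gamma_l<1$. Iterating \eqref{eq:down} and using \eqref{eq:g}, we get
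\[h_{\le l}\le K\frac{1+\tau\gamma_l^2}{1-\gamma_l}\,\phi.\]
For $\phi=\phi_1$, we take $\gamma_l=\tau^{n-1}\kappa^{-n}v^{k(l)+m(l)}$. This is less than $1$ for an ordinary letter by definition, and for $n\geq2$ because $\tau<\kappa^2$. Moreover,
\[\sum_l\gamma_l\le\tau^{-1}\sum_{n\geq1}(\tau B(v)/\kappa)^n<\infty.\]
So the product of the losses over all ordinary words converges. In degrees at most $d$, only finitely many Lyndon words occur, and \eqref{eq:g} and \eqref{eq:down} involve only such degrees. Hence the bound $O(\phi_1)$ survives any interval of ordinary words.

The bound $O(\phi_1+\phi_2)$ similarly survives any interval of ordinary words above $\xi_1\xi_2$. Such words have $n\geq2$ and use only the four largest letters. For $\phi_2$ we may take $\gamma_l=\tau^{n-1}2^{n/2}\le1/10$, and $\sum_n4^n\tau^{n-1}2^{n/2}$ converges.

\emph{Special letters.} For a special letter $a$, iterating \eqref{eq:down} would lose too much, so we move up in degree instead. We use the exact sequence
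\begin{equation}\label{eq:les}
\Tor_{j+1}(\fM,Y_a)_{d+d(a)}\to\Tor_{j+1}(\fM,\C)_{d+d(a)}\xrightarrow{\ \partial\ }\Tor_j(\fM,\C)_d\to\Tor_j(\fM,Y_a)_{d+d(a)}
\end{equation}
over $\fA_{\le a}$. The map $\partial$ preserves $i=N-j$, and the last group has index $i+1$. We bound the cokernel of $\partial^r$ by the sum of the successive cokernels, and its image by its source. This gives
\begin{equation}\label{eq:up}
h_{\le a}(d)\le\tau^{-1}\sum_{r\geq1}g_a(d+rd(a))+\rho_a(d),\qquad\rho_a(d)=\sum_i\tau^i\limsup_{r\to\infty}b_i^{\le a}(d+rd(a)).
\end{equation}
If $m(a)>0$, then $\partial^3=0$ by Lemma \ref{lm:lyndon}(c). In that case we may stop the sum at $r=3$ and omit $\rho_a$, so the bound $O(\phi_1)$ survives. We have now shown that $h_{<\xi_1\xi_2}\ll\phi_1$.

It remains to pass the four largest letters. For these, $\sum_r\phi_1(d+rd(a))\ll\phi_1(d)$, since $\kappa<v^2$. The same holds for $\phi_2$ when $a\neq\xi_1\xi_2$. To bound $\rho_a$, we filter $\fA\otimes_{\fA_{\le a}}\C$ by length. Lemma \ref{lm:lyndon}(a) gives
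\[b_i^{\le a}(d)\le\sum_ub_{i-|u|}(d-d(u)),\]
where $u$ runs over the words with all factors greater than $a$, and $|u|$ is the length. There are at most $4^n$ such words of length $n$, and they have $m(u)=0$. For fixed $i$, the sum is finite. By Lemma \ref{lm:tor} and (Z1),
\[b_i(N,k,m)\ll(1+m)^3\sum_{k-4\le k'\le k}\ \sum_{m'\le m}\dim H^i(X_N,\psi\otimes\Lambda^{k'}V\otimes\Sym^{m'}V).\]

For $a=\xi_1\xi_2$, the quantity $2N-k$ is constant along $d+rd(a)$. We apply Lemma \ref{lm:stable}(a) to $\det V\otimes\Lambda^{\dim V-k'}V$. As $10\tau\le1/2$, we get
\[\rho_a(d)\ll\sum_u\tau^{|u|}\phi_2(d-d(u))\le\phi_2(d)\sum_{n\geq0}(4\sqrt2\,\tau)^n\ll\phi_2(d).\]
For $a=\xi_2$ and $a=\xi_1$, the quantity $k-N$ is constant, so $\rho_a=0$ by Lemma \ref{lm:middle}. Hence $h_{<1}\ll\phi_1+\phi_2$, and \eqref{eq:g} gives the bound for $g_1$.

For $a=1$, the degree $k$ is constant, and Lemma \ref{lm:stable}(a) gives $\rho_1\ll(1+m)^4$. Finally, $\fA_{\le1}=\fA$, and $h(d)=0$ unless $k\le2N+2s$, in which case $\phi_2\ll(1+m)^4$. So \eqref{eq:up} gives the bound for $h$.
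\end{proof}

\section{Contribution of the long terms}\label{sec:long}

\begin{proposition}\label{pr:coh}
Let $1\le\sigma<\sigma_q$. There is $\delta=\delta(q,\sigma)>0$ such that, for $k\le N+O(1)$ and $N/4\le k+m\le2\sigma N+O(1)$,
\begin{equation}\label{eq:coh}
\sum_iq^{-i/2}\dim H^i(X_N,\psi\otimes\Lambda^kV\otimes V_{[m]})\ll q^{-\delta N}.
\end{equation}
\end{proposition}

\begin{proof}
We first reduce to the case where (Z2) applies. The cohomology of $X_N$ injects into that of the finite cover on which one root $y_0$ of $D$ is marked. This cover fibres over $U$, which is homotopy equivalent to a wedge of $s$ circles. So it is enough to prove \eqref{eq:coh} for one fibre $X_{N-1}(U\setminus y_0)$. We move $y_0$ to infinity by a M\"obius transformation. Up to a quadratic character, $V$ becomes the local system attached to a quadratic twist of $\cF$, which depends only on the parity of $N$. The monodromy at infinity is now $-1$. After renaming, we may assume that (Z2) holds for $N$, and hence for all $N'\equiv N\bmod2$.

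Choose $\tau$ and $v$ with
\[q^{-1/2}<\tau<e^{-2F(\sigma)},\qquad v=e^{-\arsinh(1/\sigma)}.\]
Then $\tau<(1+\sqrt2)^{-4}<1/20$. We have $(1+v)/(1-v)=e^{\arsinh\sigma}$, so $B(v)v^{-2\sigma}=e^{2F(\sigma)}$ and $\tau B(v)<v^{2\sigma}$. The function $\arsinh\sigma-\sigma\arsinh(1/\sigma)$ vanishes at $\sigma=1$, and for $\sigma\geq1$ its derivative is at least $2(1+\sigma^2)^{-1/2}-1/\sigma>0$. So $\tau^{1/2}<e^{-F(\sigma)}\le v^{2\sigma}$. We can therefore apply Proposition \ref{pr:betti} with some $\kappa<v^{2\sigma}\le v^2$.

We obtain $h(N,k,m)\ll N^4$. We also obtain $c>0$ such that
\[g_1(N',k',m')\ll e^{-cN}\qquad\text{for all }N'\geq N,\ k'\le k,\ m'\le m.\]
The left side is a polynomial in $\tau$ with non-negative integer coefficients. So there is $0<\epsilon<1/20$ such that, for large $N$, its coefficients of index at most $\epsilon N+1$ vanish. By \eqref{eq:les} with $a=1$, the number $b_i(N',k',m')$ is independent of $N'\geq N$ whenever $i\le\epsilon N$.

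Let $\tilde b_i(N,k,m)$ be the dimension appearing in \eqref{eq:coh}. For $N'\equiv N\bmod2$, (Z2) gives
\[\sum_{k',m'}b_i(N',k',m')w^{k'}z^{m'}=\frac{(1+w)^2}{(1-z)^2(1-z^2)}\sum_{k',m'}\tilde b_i(N',k',m')w^{k'}z^{m'}.\]
Thus $\tilde b_i\le b_i$. Inverting the relation shows that $\tilde b_i(N,k,m)=\tilde b_i(N',k,m)$ for $i\le\epsilon N$. We let $N'\to\infty$. Since $k+m\geq N/4>4i+2$, Lemma \ref{lm:stable}(b) gives $\tilde b_i(N,k,m)=0$ for these $i$. The left side of \eqref{eq:coh} is therefore at most
\[\sum_{i>\epsilon N}q^{-i/2}b_i(N,k,m)\le(\tau\sqrt q)^{-\epsilon N}h(N,k,m)\ll N^4(\tau\sqrt q)^{-\epsilon N},\]
and $\tau\sqrt q>1$.
\end{proof}

\begin{proposition}\label{pr:long}
Let $1\le\sigma<\sigma_q$. For $k\le M/2$ and $N/4\le k+m\le\sigma M$, we have $r_N(k,m)\ll q^{-\delta N}$.
\end{proposition}

\begin{proof}
The constructions of Section \ref{sec:conf} make sense in $\ell$-adic cohomology over $\F_q$, with $U=\mathbb A^1\setminus\{R=0\}$ and $\cF=H^1(E)$. The sheaf $\cF$ is tame because $p\geq5$. Its determinant is geometrically trivial, and it is geometrically irreducible because $j(E)$ is not constant \cite[3.5.5]{De}. The sheaf $V(1)$ is lisse and pure of weight zero, and its Frobenius at $D$ is $\Theta_D$ \cite{De,Ka2}.

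We detect the congruence $D\equiv C$ by Dirichlet characters $\psi$ modulo $R$. Since $R$ is square-free, each is the trace function of a tame character. The trace formula and Deligne's bound \cite[3.3.1]{De} give
\[\Big|\sum_{D\in X_N(\F_q)}\psi(D)\tr\big(\Theta_D\mid\Lambda^kV\otimes V_{[m]}\big)\Big|\le\sum_iq^{N-i/2}\dim H_c^{2N-i}\big(X_{N,\overline{\F}_q},\psi\otimes\Lambda^kV\otimes V_{[m]}\big).\]

These dimensions can be computed over $\C$, as in \cite[Proposition 7.7]{EVW}. Lift the roots of $R$ to the Witt vectors of $\overline{\F}_q$. By the specialization theorem for tame fundamental groups \cite[XIII]{SGA}, the sheaves $\cF$ and $\psi$ extend to the lift of $U$, with the same geometric monodromy groups in characteristic zero. Then $V$ extends to a lisse sheaf on the lift of $X_N$. The lifted ordered configuration space is the complement of a relative normal crossings divisor in a smooth proper scheme, over a base of generic characteristic zero. So the compactly supported cohomology of any lisse sheaf on it is the same on the two geometric fibres \cite[4.7.1]{Ka1}. We take $S_N$-invariants and compare with singular cohomology.

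Proposition \ref{pr:coh} and $|\mathcal H_{N,C}|\asymp q^N$ now give the result.
\end{proof}

\noindent\textbf{Remark.} The range of Proposition \ref{pr:coh} is optimal. The space $X_N$ has no cohomology above degree $N$, and its Euler characteristic $(-1)^N\binom{N+s-2}{N}$ is not zero. So the left side of \eqref{eq:coh} is at least $q^{-N/2}\dim(\Lambda^kV\otimes V_{[m]})$. Take $k\sim2Nv/(1+v)$ and $k+m\sim2\sigma N$, with $v$ as above. By Stirling's formula, the dimension is $e^{(2F(\sigma)+o(1))N}$. Hence the sum in \eqref{eq:coh} grows exponentially when $\sigma>\sigma_q$. To go further with these groups, one needs more information about the Frobenius eigenvalues than Deligne's upper bound.

\section{One-level density}

Let $\phi$ be an even function whose Fourier transform is Lipschitz and compactly supported. For $\Theta\in O(M)$, put
\[Z_\phi(\Theta)=\hat\phi(0)+\frac2M\sum_{n\geq1}\hat\phi\Big(\frac nM\Big)\tr\Theta^n.\]
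If $\phi(x)\ll(1+|x|)^{-2}$, Poisson summation gives $Z_\phi(\Theta)=\sum_j\sum_{r\in\mathbb Z}\phi\big(M(\frac{\theta_j}{2\pi}-r)\big)$, where the $e^{i\theta_j}$ are the eigenvalues of $\Theta$.

\begin{corollary}\label{cor:density}
If $q\geq1163$ and $\operatorname{supp}\hat\phi\subset(-\sigma_q,\sigma_q)$, then
\begin{align*}
\langle Z_\phi\rangle_{N,C}&=\int_{O^\varepsilon(M)}Z_\phi(\Theta)\,d\Theta+O_\phi(1/N)\\
&=\hat\phi(0)+\frac{\phi(0)}2-\frac\varepsilon2\int_{|y|\geq1}\hat\phi(y)\,dy+O_\phi(1/N).
\end{align*}
\end{corollary}

\begin{proof}
We apply Theorem \ref{thm:main} to each term. By \eqref{eq:c}, the numbers $c_n$ and $c'_{n-M}$ contribute $O(1/M)$ in total. The second line follows from \eqref{eq:haar} by comparing a Riemann sum with its integral.
\end{proof}

\noindent\textbf{Remark.} The term containing $\varepsilon$ vanishes for the support $(-1,1)$ of \cite{CL}. With the larger support, the corollary identifies the symmetry as $SO(\mathrm{even})$ when $\varepsilon=1$ and as $SO(\mathrm{odd})$ when $\varepsilon=-1$.

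\section{Average rank and non-vanishing}

The analytic rank of the twist by $D$ is the order of vanishing of $\mathcal L_D$ at $w=1$.

\begin{theorem}\label{thm:rank}
Let $q\geq1163$. The following hold in $\mathcal H_{N,C}$, up to $o(1)$ as $N\to\infty$.
\begin{enumerate}
\item[(a)] If $\varepsilon=1$, the average analytic rank is at most $\frac2{\sigma_q}-\frac1{2\sigma_q^2}$, and the proportion of twists of rank zero is at least $\big(1-\frac1{2\sigma_q}\big)^2$.
\item[(b)] If $\varepsilon=-1$, the average analytic rank is at most $1+\frac1{2\sigma_q^2}$, and the proportion of twists of rank one is at least $1-\frac1{4\sigma_q^2}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $\phi(x)=\big(\frac{\sin\pi\sigma x}{\pi\sigma x}\big)^2$ with $1\le\sigma<\sigma_q$. Since $\phi\geq0$ and $\phi(0)=1$, the rank is at most $Z_\phi(\Theta_D)$. By Corollary \ref{cor:density}, its average is at most
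\[\frac1\sigma+\frac12-\frac\varepsilon2\Big(1-\frac1\sigma\Big)^2+o(1).\]
We let $\sigma\to\sigma_q$. The rank is even when $\varepsilon=1$ and odd when $\varepsilon=-1$, so a rank that is not minimal exceeds the minimum by at least two. This gives the proportions.
\end{proof}

\noindent\textbf{Remark.} Replacing $\sigma_q$ by $1$ recovers the bound $3/2$ and the proportions $25\%$ and $75\%$ found for the two signs in \cite{CL}. When the two signs are equally frequent, the average rank over the whole family is at most $\frac12+\frac1{\sigma_q}+o(1)$. This exceeds Goldfeld's predicted value $\frac12$ by about $2eq^{-1/4}$, uniformly in $E$. For Selmer ranks, Ellenberg and Landesman \cite{EL} proved the minimalist distribution in such families when $q\to\infty$ after $N\to\infty$.

\begin{thebibliography}{BDPW}
\bibitem[BDPW]{BDPW} J. Bergstr\"om, A. Diaconu, D. Petersen and C. Westerland, \emph{Hyperelliptic curves, the scanning map, and moments of families of quadratic $L$-functions}, arXiv:2302.07664.
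\bibitem[CL]{CL} A. Comeau-Lapointe, \emph{One-level density of the family of twists of an elliptic curve over function fields}, arXiv:2012.09947.
\bibitem[CFZ]{CFZ} J. B. Conrey, D. W. Farmer and M. R. Zirnbauer, \emph{Autocorrelation of ratios of $L$-functions}, Commun. Number Theory Phys. 2 (2008).
\bibitem[De]{De} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
\bibitem[EL]{EL} J. S. Ellenberg and A. Landesman, \emph{Homological stability for generalized Hurwitz spaces and Selmer groups in quadratic twist families over function fields}, arXiv:2310.16286.
\bibitem[ES]{ES} J. S. Ellenberg and M. Shusterman, \emph{Averages of arithmetic functions over conductors of function fields}, arXiv:2601.01242.
\bibitem[ETW]{ETW} J. S. Ellenberg, T. Tran and C. Westerland, \emph{Fox--Neuwirth--Fuks cells, quantum shuffle algebras, and Malle's conjecture for function fields}, arXiv:1701.04541.
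\bibitem[EVW]{EVW} J. S. Ellenberg, A. Venkatesh and C. Westerland, \emph{Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields}, Ann. of Math. 183 (2016).
\bibitem[Ge]{Ge} E. Getzler, \emph{Resolving mixed Hodge modules on configuration spaces}, Duke Math. J. 96 (1999).
\bibitem[Ho]{Ho} A. T. N. Hoang, \emph{Fox--Neuwirth cells, quantum shuffle algebras, and character sums of the resultant}, arXiv:2308.01410.
\bibitem[HTW]{HTW} R. Howe, E.-C. Tan and J. Willenbring, \emph{Stable branching rules for classical symmetric pairs}, Trans. Amer. Math. Soc. 357 (2005).
\bibitem[Ka1]{Ka1} N. M. Katz, \emph{Sommes exponentielles}, Ast\'erisque 79 (1980).
\bibitem[Ka2]{Ka2} N. M. Katz, \emph{Twisted $L$-functions and monodromy}, Ann. of Math. Studies 150, 2002.
\bibitem[KS]{KS} N. M. Katz and P. Sarnak, \emph{Random matrices, Frobenius eigenvalues, and monodromy}, AMS Colloq. Publ. 45, 1999.
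\bibitem[Ma1]{Ma1} Z. Y. Ma, \emph{Optimal homological vanishing: cancellation of character sums and Patterson's conjecture over $\F_q[t]$}, arXiv:2606.26440.
\bibitem[Ma2]{Ma2} Z. Y. Ma, \emph{Optimal homological stability: bounding secondary terms of Cohen--Lenstra moments and $S_d$-fields over $\F_q[t]$}, arXiv:2611.23721.
\bibitem[MS]{MS} P. Meisner and A. S\"odergren, \emph{Low-lying zeros in families of elliptic curve $L$-functions over function fields}, Finite Fields Appl. 84 (2022), 102096.
\bibitem[MPPR]{MPPR} J. Miller, P. Patzt, D. Petersen and O. Randal-Williams, \emph{Uniform twisted homological stability}, arXiv:2402.00354.
\bibitem[Pe]{Pe} D. Petersen, \emph{Cohomology of generalized configuration spaces}, Compos. Math. 156 (2020), arXiv:1807.07293.
\bibitem[Ra]{Ra} D. E. Radford, \emph{A natural ring basis for the shuffle algebra and an application to group schemes}, J. Algebra 58 (1979).
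\bibitem[Re]{Re} C. Reutenauer, \emph{Free Lie algebras}, Oxford University Press, 1993.
\bibitem[Ru]{Ru} Z. Rudnick, \emph{Traces of high powers of the Frobenius class in the hyperelliptic ensemble}, Acta Arith. 143 (2010).
\bibitem[SGA1]{SGA} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224, 1971.
\bibitem[Uf]{Uf} S. Ufer, \emph{PBW bases for a class of braided Hopf algebras}, arXiv:math/0311504.
\bibitem[Wa]{Wa} V. Y. Wang, \emph{Notes on zeta ratio stabilization}, arXiv:2402.01214.
\end{thebibliography}

\end{document}
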